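\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Proj}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ph}{\varphi}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{GLOBAL WELL-POSEDNESS OF THE YANG-MILLS-DIRAC EQUATIONS
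IN $1+4$ DIMENSIONS FOR SMALL CRITICAL DATA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For any compact gauge group, the massless Yang-Mills-Dirac system on
$\R^{1+4}$ in the Coulomb gauge is shown to be globally well-posed for
data which are small in the scale invariant Sobolev norm. A Higgs field
with Yukawa and quartic couplings may be included. This was known for pure
Yang-Mills fields \cite{Kr-Ta} and for the abelian systems
\cite{KST, Ga-Oh}. The main new tool is an endpoint case of the improved
Strichartz estimate of Klainerman and Tataru, which places the
non-dynamical variable in $L^1_t L^\infty_x$.
\end{abstract}

\section{Introduction}

We prove global well-posedness (GWP) of the massless Yang-Mills-Dirac
(YMD) equations on $\R^{1+4}$, in the Coulomb gauge, when the connection is
initially small in $\dot H^1 \times L^2$ and the spinor in $\dot H^{1/2}$.
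These are the norms left invariant by the scaling of the equations. The
gauge group is any compact Lie group, the spinor lies in any unitary
representation, and no decay or symmetry is assumed. We also allow a
massless Higgs field, with Yukawa coupling and a quartic potential of
either sign.

Three special cases were known. Krieger-Sterbenz-Tataru \cite{KST} treated
the Maxwell-Klein-Gordon system, Krieger-Tataru \cite{Kr-Ta} the pure
Yang-Mills equations, and Gavrus-Oh \cite{Ga-Oh} the Maxwell-Dirac system.
These papers were preceded by the almost optimal local results of
Klainerman-Tataru \cite{Kl-Ta} and Selberg \cite{Se}, and by the critical
results of Rodnianski-Tao \cite{Ro-Ta} and Krieger-Sterbenz \cite{Kr-St} in
six or more space dimensions. For pure Yang-Mills fields there is also a
large data theory, due to Oh-Tataru \cite{Oh-Ta}. It depends on the
positivity of the energy, which is lost when a spinor is present.

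For a non-abelian field coupled to a spinor, the earlier work known to us
concerns dimension $1+3$. Choquet-Bruhat and Christodoulou \cite{Ch-Ch}
proved global existence for small, smooth and decaying data. Pecher
\cite{Pe1, Pe2} proved local well-posedness above the critical regularity,
and Hong \cite{Ho} studied Besov data with additional angular regularity.
We know of no result for such a system in the critical Sobolev space, in
any dimension.

Our proof does not use the estimates of \cite{KST, Kr-Ta, Ga-Oh}. In those
papers, the part of the connection generated by two high frequency waves is
not estimated on its own. It is substituted back into the equation, and the
resulting expression is controlled by null frame spaces and the trilinear
cancellation of Machedon-Sterbenz \cite{Ma-St}. We show that in $1+4$
dimensions this step can be avoided, because of the endpoint estimate in
Theorem \ref{EndpointTheorem} below. Only bilinear estimates are then
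needed, and they are the same for all the fields. This is why the coupled
system can be treated at once.

Several of our tools come from earlier work. As in \cite{Se}, we solve the
elliptic equations to get a purely hyperbolic system, and bound the
non-dynamical variable by an improved Strichartz estimate. The null
structure is that of Klainerman-Machedon \cite{Kl-Ma} and
D'Ancona-Foschi-Selberg \cite{DFS}. Our norms $N$ and $Z$ are modelled on
those of \cite{KST}, and we estimate differences below the critical
regularity as in \cite{Kr-Ta}. The idea of removing the low frequency part
of the connection by a direction dependent gauge transformation, with small
angles excluded, is due to \cite{Ro-Ta}. Building a non-abelian
transformation scale by scale goes back to Tao \cite{Tao}; see also
\cite{Kr-Ta}. Our version is a product of unitary operators ordered by
modulation rather than by frequency, which makes the error easy to bound.

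\subsection{The Yang-Mills-Dirac system}

Indices are raised with the metric $\operatorname{diag}(-1,1,1,1,1)$, and
repeated indices are summed. Greek indices range over $0,\dots,4$, and
$k,l$ over $1,\dots,4$.

Let $G$ be a compact Lie group, and fix an invariant inner product on its
Lie algebra $\g$. Let $\mathbb V_0$ be a real orthogonal and $\mathbb V_1$
a unitary representation of $G$, both of finite dimension. The unknowns are
\[
  A_\mu : \R^{1+4} \to \g, \qquad \Phi : \R^{1+4} \to \mathbb V_0, \qquad
  \psi : \R^{1+4} \to \C^4 \otimes \mathbb V_1 .
\]
The action of $\g$ on any representation, including the adjoint one, is
written as a product. Set $\DD_\mu = \partial_\mu + A_\mu$ and
$F_{\mu\nu} = \partial_\mu A_\nu - \partial_\nu A_\mu + [A_\mu,A_\nu]$.
Let $\alpha^0$ be the identity on $\C^4$, and let
$\alpha^1,\dots,\alpha^4,\beta$ be anticommuting Hermitian matrices with
square one. Let $q$ be an invariant quartic form on $\mathbb V_0$, and
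$\Gamma$ an equivariant linear map from $\mathbb V_0$ to the Hermitian
operators on $\mathbb V_1$. The equations are
\begin{equation}\label{YMD}
  \DD_\nu F^{\mu\nu} = J^\mu, \qquad
  \DD^\mu \DD_\mu \Phi = \nabla q(\Phi) + y(\psi), \qquad
  \alpha^\mu \DD_\mu \psi = - i \beta \Gamma(\Phi) \psi,
\end{equation}
where, for $X \in \g$ and $\Phi' \in \mathbb V_0$,
\[
  \ip{J^\mu}{X} = \ip{iX\alpha^\mu \psi}{\psi} - \ip{X\Phi}{\DD^\mu \Phi},
  \qquad
  \ip{y(\psi)}{\Phi'} = \ip{\beta\Gamma(\Phi')\psi}{\psi}.
\]
The YMD system proper is the case $\mathbb V_0 = 0$. For any connection,
the last two equations in \eqref{YMD} imply
\begin{equation}\label{Conservation}
  \DD_\mu J^\mu = 0 .
\end{equation}
Indeed, the spinor contributes
$\ip{\beta[X,\Gamma(\Phi)]\psi}{\psi} = \ip{y(\psi)}{X\Phi}$ to
$\ip{\DD_\mu J^\mu}{X}$. The scalar contributes the negative of this,
since $q$ is invariant.

\subsection{Main result}

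We impose the Coulomb condition $\partial_k A_k = 0$ and write $A = (A_k)$.
Let $\Proj$ be the projection onto divergence free fields. The electric
field $E_k = F_{0k}$ splits as $E = e + \nabla f$ with $e = \Proj E$. With
$\pi = \DD_0 \Phi$, the dynamical variables are
$\uu = (A,e,\Phi,\pi,\psi)$. They are measured in
\[
  \HH^\sigma = \dot H^\sigma \times \dot H^{\sigma-1} \times \dot H^\sigma
  \times \dot H^{\sigma-1} \times \dot H^{\sigma-1/2},
\]
where $A$ and $e$ are understood to be divergence free. There is no other
constraint on the data, since $f$ and $A_0$ are recovered from $\uu$ by
solving elliptic equations. We call a solution \emph{regular} if $\uu$ is
continuous in time with values in $\HH^1 \cap \HH^3$, and $A_0, f$ with
values in $\dot H^1$.

\begin{theorem}\label{MainTheorem}
There is an $\varepsilon > 0$, depending only on the group, the
representations and the couplings, such that the following holds for
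\eqref{YMD} in the Coulomb gauge. Let $\mathbf B$ be the open ball of
radius $\varepsilon$ about the origin in $\HH^1$.
\begin{itemize}
\item[(a)] For $\uu(0) \in \mathbf B \cap \HH^3$ there is a unique regular
solution on $\R^{1+4}$. It satisfies, for $1 \le \sigma \le 3$,
\[
  \sup_{t \in \R} \norm{\uu(t)}_{\HH^\sigma}
  \lesssim \norm{\uu(0)}_{\HH^\sigma},
  \qquad
  \norm{A_0}_{L^1_t L^\infty_x} \lesssim \norm{\uu(0)}_{\HH^1}^2 .
\]
\item[(b)] If also $\uu(0) \in \HH^n$ for an integer $n > 3$, then
$\uu \in C(\R,\HH^n)$. If this holds for every $n$, the solution is smooth.
\item[(c)] For every $T < \infty$, the solution map has a unique continuous
extension $\mathbf B \to C([-T,T],\HH^1)$. The fields so obtained solve
\eqref{YMD} on $\R^{1+4}$ in the sense of distributions, and obey the
bounds in \emph{(a)} with $\sigma = 1$.
\end{itemize}
\end{theorem}

This is the notion of well-posedness used in \cite{KST, Ga-Oh}. In
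particular, rough solutions are unique as limits of regular ones; we do not
prove uniqueness in the whole class $C(\R,\HH^1)$.

\subsection{Scaling and the endpoint estimate}

The system is invariant under
\begin{equation}\label{Scaling}
  (A_\mu,\Phi,\psi)(t,x) \longrightarrow
  (\ell A_\mu, \ell \Phi, \ell^{3/2}\psi)(\ell t,\ell x), \qquad \ell > 0,
\end{equation}
and so is the norm of $\HH^1$. Thus nothing is gained by shortening the
time interval, and every dyadic sum must converge without a logarithmic
loss.

The natural invariant norm for $A_0$ is $L^1_tL^\infty_x$. To leading order
$A_0$ has the form $\Delta^{-1}(uv)$, with $u,v$ free waves. The estimate
of \cite{Kl-Ta} bounds $(-\Delta)^{-\sigma/2}(uv)$ in this norm for
$0 < \sigma < 2$, and just misses the case we need. For a function $g$ on
$\R^4$ set
\[
  m_R(g) = \frac1R \sup_{y \in \R^4} \norm{g}_{L^2(\abs{x-y} < R)} .
\]

\begin{theorem}\label{EndpointTheorem}
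If $u = e^{\pm it\sqrt{-\Delta}} u_0$ on $\R^{1+4}$, then
\[
  \sum_{R \in 2^{\mathbb Z}} \int_\R m_R(u(t))^2 \, dt
  \lesssim \norm{u_0}_{\dot H^{1/2}}^2 .
\]
Consequently, any two such waves satisfy
\[
  \norm{\Delta^{-1}(uv)}_{L^1_tL^\infty_x}
  \lesssim \norm{u_0}_{\dot H^{1/2}} \norm{v_0}_{\dot H^{1/2}}.
\]
\end{theorem}

For a single $R$ this is essentially the physical space form of the
improved Strichartz estimate given by Klainerman-Rodnianski-Tao \cite{KRT}.
The new point is that one can sum over $R$. The proof, in a form which also
applies to covariant waves, is in the Appendix.

\subsection{Function spaces}\label{Spaces}

From now on $\la,\La,\mu,\nu,R,j$ are dyadic numbers, and $\theta,\ph$ are
dyadic numbers $\le 1$. We write $D = -i\nabla$ and
$L^pL^r = L^p_tL^r_x$. Let $u_\la = P_\la u$ be the Littlewood-Paley piece
supported in $\la/2 \le \abs\xi \le 2\la$. Let $\wt P_\la$ have a smooth,
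real, radial symbol which equals one for $\la/4 \le \abs\xi \le 4\la$ and
is supported in $\la/8 \le \abs\xi \le 8\la$. We say that $u$ \emph{has
frequency} $\la$ if its spatial Fourier support lies in
$\la/16 \le \abs\xi \le 16\la$.

Each function $u(t,x)$ carries a sign $s = \pm$, and we put
\[
  H = s\abs D, \qquad L = \partial_t + iH, \qquad
  \omega = s\xi/\abs\xi, \qquad \wt u(t) = e^{itH}u(t).
\]
On tuples these operators act componentwise. The time frequencies of
$\wt u$ are the \emph{modulations} of $u$. Fix a real, even
$\chi \in C_c^\infty(-2,2)$ equal to one on $[-1,1]$. Let $Q_{<j}$ act on
$\wt u$ as $\chi(D_t/j)$, and put $Q_{\ge j} = 1 - Q_{<j}$. Then
$Q_{\ge j} = K_j L$, where
\[
  K_j F(t) = \int \mathsf k(jr)\, e^{-irH} F(t-r) \, dr, \qquad
  \mathsf k(r) = \one_{r > 0} - \int_{-\infty}^r \check\chi .
\]
The function $\mathsf k$ is real, bounded and rapidly decreasing.

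For each $\theta$ fix a smooth partition of unity $\{p_\kappa\}$ on the
sphere, adapted to boundedly overlapping caps $\kappa$ of radius $\theta$,
and set
\[
  M_\theta(u) = \sup_\kappa \norm{p_\kappa(sD/\abs D) u}_{L^\infty_x}.
\]

For functions of frequency $\la$ we use the following norms:
\begin{align*}
  \norm{u}_{\cE} &= \norm{u}_{L^\infty L^2}
   + \sup_{h > 0} h^{-1/2} \norm{\wt u(\cdot + h) - \wt u}_{L^2L^2}, \\
  \norm{u}_Y &= \la \norm{u}_{L^\infty L^2}
   + \la^{1/2} \Bigl( \sum_R \norm{m_R(u)}_{L^2_t}^2 \Bigr)^{1/2}, \\
  \norm{u}_S &= \la\norm{u}_{\cE} + \norm{u}_Y, \\
  \norm{u}_W &= \la\norm{u}_{L^\infty L^2} + \la^{3/2}\norm{u}_{L^2L^2}, \\
  \norm{u}_Z &= \sum_\ph \ph \norm{M_\ph(Q_{\ge c\la\ph^2} u)}_{L^1_t}.
\end{align*}
Here $c$ is a small dyadic constant, fixed in section \ref{Angular}. The
norm $\cE$ is also used without frequency localization. It satisfies
\begin{equation}\label{HighMod}
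  \norm{Q_{\ge j} u}_{L^2L^2} \lesssim j^{-1/2} \norm{u}_{\cE}.
\end{equation}
Multiplication by the indicator $\one_I$ of a time interval is bounded on
$\cE$ and on $S$, uniformly in $I$.

For a source term $F \in L^1L^2$ of frequency $\la$, put
$z_\ph(F) = \ph\norm{M_\ph(K_{c\la\ph^2}F)}_{L^1_t}$ and
\begin{gather*}
  \norm{F}_N = \la \sup_{\norm{g}_{\cE} \le 1}
    \Bigl\lvert \int \ip{F}{g}_{L^2} \, dt \Bigr\rvert, \qquad
  \norm{F}_{\cZ} = \sum_\ph z_\ph(F), \\
  \norm{F}_{N^\sharp} = \norm{F}_N + \sup_\ph \ph^{-1/2} z_\ph(F).
\end{gather*}
Thus $\norm{u}_Z = \norm{Lu}_{\cZ}$.

We record some consequences of the uncertainty principle. A \emph{cap
multiplier} at scale $(\la,\theta)$ has a symbol supported where
$\abs\xi \sim \la$ and $\omega$ is within $O(\theta)$ of some
$\omega_\kappa$, and is smooth on the corresponding box of dimensions
$\la \times (\la\theta)^3$. Its kernel $\mathcal K$ is
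$O(\la^4\theta^3(1 + \la\abs{x\cdot\omega_\kappa}
+ \la\theta\abs x)^{-10})$. Hence, for every function $g$,
\begin{equation}\label{Kernel}
  \norm{\mathcal K}_{L^1} \lesssim 1, \qquad
  \abs{\mathcal K * g}^2 \lesssim \abs{\mathcal K} * \abs g^2
  \lesssim \la^2\theta \, m_{1/(\la\theta)}(g)^2 .
\end{equation}
If $u$ has frequency $\la$, it follows that
$\norm{\mathcal K * u}_{L^\infty} \lesssim M_\theta(u)$, that
$M_\ph(u) \lesssim M_\theta(u)$ for $\ph \lesssim \theta$, and that
\begin{equation}\label{Bernstein}
  M_\theta(u) \lesssim \la\theta^{1/2} m_{1/(\la\theta)}(u)
  \le \la^2\theta^{3/2}\norm{u}_{L^2}.
\end{equation}
Taking $\theta = 1$ gives
\begin{equation}\label{SmallR}
  m_R(u) \lesssim R \norm{u}_{L^\infty} \lesssim R\la \, m_{1/\la}(u).
\end{equation}
In particular, $\norm{u}_{L^2L^\infty} \lesssim \la^{1/2}\norm{u}_Y$ and
$\norm{u}_Y \lesssim \norm{u}_W$.

On a cap, $e^{-irH}$ is a translation composed with a cap multiplier whose
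bounds grow polynomially in $\abs r \la\theta^2$. So if
$j \gtrsim \la\theta^2$, the operators $Q_{<j}$ and $jK_j$ are bounded in
the norm $\norm{M_\theta(\cdot)}_{L^1_t}$. If $F$ has no modulations in
$(-2j,2j)$, then $K_{j'}F = K_jF$ for $j' \le j$, and therefore
\begin{equation}\label{zBound}
  z_\ph(F) \lesssim \frac{\ph}{\max(\la\ph^2,j)} \norm{M_\ph(F)}_{L^1_t}.
\end{equation}
With $j = 0$ this holds for every $F$. Together with \eqref{Bernstein} it
gives
\begin{equation}\label{L1L2}
  \norm{F}_N + \norm{F}_{\cZ} \lesssim \norm{F}_{N^\sharp}
  \lesssim \la\norm{F}_{L^1L^2}.
\end{equation}

Dynamical variables will be measured in $S$ and non-dynamical ones in $W$.
We write $\norm{u}$ for whichever applies. If $u$ has frequency
$\la \gtrsim \mu$, set
\[
  \rho_{\mu,\theta}(u) = \la^{1/2}\norm{m_{1/(\mu\theta)}(u)}_{L^2_t}
  + (\mu/\la)^{1/2}\norm{u}, \qquad
  \rho_\mu(u) = \sum_\theta \theta^{1/2}\rho_{\mu,\theta}(u).
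\]
The sum over $R$ in the definition of $Y$ is used through the inequality
\begin{equation}\label{rho}
  \sum_{\mu \lesssim \la} \rho_\mu(u)^2 \lesssim \norm{u}^2 .
\end{equation}

\subsection{Reformulation of the YMD system}

The Gauss law $\DD_kE_k = -J^0$ and the divergence of the identity
$\partial_tA = E + \nabla A_0 + [A,A_0]$ give
\begin{equation}\label{Elliptic}
  \Delta f = -[A_k,E_k] - J^0, \qquad
  \Delta A_0 = [A_k, E_k - \partial_kA_0] + J^0 .
\end{equation}
The evolution equations are
\begin{subequations}\label{Evolution}
\begin{align}
  \partial_t A &= e - \Proj[A_0,A], &
  \partial_t e_l &= \Proj\bigl(\DD_kF_{kl} - [A_0,E_l] + J^l\bigr), \\
  \partial_t \Phi &= \pi - A_0\Phi, &
  \partial_t \pi &= \DD_k\DD_k\Phi - A_0\pi - \nabla q(\Phi) - y(\psi),
\end{align}
together with
\begin{equation}
  \partial_t\psi + \alpha^k\partial_k\psi
  = -\bigl(A_0 + \alpha^kA_k + i\beta\Gamma(\Phi)\bigr)\psi .
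\end{equation}
\end{subequations}
Here $\DD_kF_{kl} = \Delta A_l + 2[A_k,\partial_kA_l] - [A_k,\partial_lA_k]
+ [A_k,[A_k,A_l]]$.

Let $B = (A,\Phi)$ and
$\Pi(\omega) = \frac12(1 + \alpha\cdot\omega)$. For $s = \pm$ define
\[
  B^s = \tfrac12\bigl(B + is\abs D^{-1}(e,\pi)\bigr), \quad
  \psi^s = \abs D^{-1/2}\Pi(sD/\abs D)\psi, \quad
  U^s = \bigl(B^s,\psi^s,\overline{\psi^{-s}}\bigr).
\]
Give $U^s$ the sign $s$ and put $U = (U^+,U^-)$. Then
$\norm{U}_{\dot H^\sigma} \sim \norm{\uu}_{\HH^\sigma}$. We only consider
tuples $U$ which arise from some $\uu$ in this way. The non-dynamical
variables are collected in
\[
  w = (A_0,f,\zeta), \qquad \zeta = \abs D^{-1}(B \otimes B).
\]
Every cubic term in \eqref{Evolution} is a bilinear expression in
$\abs D\zeta$ and $B$. So with $V = (U,w)$, the equations \eqref{Elliptic}
and \eqref{Evolution} become
\begin{equation}\label{Reduced}
  LU = \cN(U,U) + \cC(w,V), \qquad w = \cG(V,V).
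\end{equation}
Here $\cN,\cC,\cG$ are bilinear Fourier multipliers in $x$, and we take
$\cN$ and $\cG$ symmetric.

To describe these operators we need some terminology. A \emph{piece} is a
bilinear multiplier $\cB(v,u)$ whose inputs have fixed signs $s_1,s_2$,
whose output has a fixed sign $s_0$, and whose symbol is supported where
$\xi_1$, $\xi_2$ and $\xi_0 = \xi_1 + \xi_2$ have frequencies $\la_1$,
$\la_2$ and $\la_0$. We write $\omega_a = s_a\xi_a/\abs{\xi_a}$, and denote
by $\mu$ and $\La$ the smallest and largest of the $\la_a$. The piece is
\emph{low-high} if $\min(\la_1,\la_2) \le 2^{-10}\la_0$. Otherwise it is
\emph{high-high}, and then $\la_0 \sim \mu$ and
$\la_1 \sim \la_2 \sim \La$.

A piece has \emph{size} $K$ if its symbol is the Fourier transform of a
measure of mass $O(K)$. Sizes multiply. A smooth homogeneous function of
degree $d$ of one $\xi_a$, cut off to its annulus, has size $\la_a^d$. A
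piece is \emph{null of size} $K$ if its symbol is a finite sum of symbols
of size $K$, each multiplied by a component of some
$\omega_a - \omega_b$.

Put $r_0 = -s_0\abs{\xi_0}$, $r_1 = s_1\abs{\xi_1}$,
$r_2 = s_2\abs{\xi_2}$ and $\Omega = r_0 + r_1 + r_2$. Since
$\sum r_a\omega_a = 0$, we have, whenever $\{a,b,d\} = \{0,1,2\}$,
\begin{equation}\label{Resonance}
  r_ar_b\abs{\omega_a - \omega_b}^2 = \Omega(\Omega - 2r_d), \qquad
  \Omega = \tfrac12\sum_{i=1}^2 r_i\abs{\omega_i - \omega_0}^2 .
\end{equation}
Finally, for $\nu \le 2^{-10}\la$ and $u$ of sign $s$, define
\[
  a_\la(A_\nu)u = s\wt P_\la\abs D^{-1/2}
  (A_\nu)_k D_k\abs D^{-1/2}\wt P_\la u .
\]

\begin{lemma}\label{Structure}
The pieces of $\cN$ are null of size $\La/\la_0$. The pieces of $\cC$ have
size $\La/\la_0$, and those of $\cG$ have size $\La/\la_0^2$. Moreover, if
$\nu \le 2^{-10}\la$ and $A$ is the connection belonging to $U$, then
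\begin{equation}\label{Leading}
  2P_\la\cN(U_\nu,U') + a_\la(A_\nu)U'_\la
\end{equation}
is a sum of $O(1)$ pieces $\cB(U_\nu,U'_{\la'})$ with $\la' \sim \la$. Each
of these is either null of size $(\nu/\la)^{1/2}$, or has size $1$ and
$s_0 \ne s_2$.
\end{lemma}

\begin{proof}
The sizes for $\cC$ and $\cG$ follow by counting derivatives, since
$(e,\pi)$ has the form $\abs D U$ and $\psi$ the form $\abs D^{1/2}U$. Up
to conjugation, there are four kinds of terms in $\cN$. We let $\Proj$ act
as the identity on $\Phi$.

\smallskip\noindent
(i) \emph{The term $is_0\abs D^{-1}\Proj(A_k\partial_kB)$.} The Coulomb
condition gives $\widehat A(\xi_1)\cdot\xi_2
= r_2\widehat A(\xi_1)\cdot(\omega_2 - \omega_1)$. So its pieces are null
of size $\la_2/\la_0$.

\smallskip\noindent
(ii) \emph{Terms $\abs D^{-1}\Proj\mathfrak a(B,\nabla B)$ with
$\mathfrak a$ antisymmetric.} These come from $[A_k,\nabla A_k]$ and from
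the Higgs current. Since $\Proj$ annihilates gradients, the derivative may
be put on either factor. Also
$\Proj(\xi_0)\xi_a = r_a\Proj(\xi_0)(\omega_a - \omega_0)$ for $a = 1,2$.
So the pieces are null of size $\min(\la_1,\la_2)/\la_0$.

\smallskip
For the other two kinds we use that any matrix
$\mathsf M = \alpha\cdot\mathsf a + \mathsf b\beta$ satisfies
\begin{equation}\label{Spinor}
  \Pi(\omega')\mathsf M\Pi(\omega) = (\mathsf a\cdot\omega)\Pi(\omega')
  + \tfrac12\alpha\cdot(\omega' - \omega)\,\Pi(-\omega)\mathsf M .
\end{equation}

\noindent
(iii) \emph{The spinor sources for $B$.} Apply \eqref{Spinor} with
$(\omega',\omega) = (\omega_1,\omega_2)$. Because of $\Proj$ we have
$\mathsf a\cdot\omega_0 = 0$. So the pieces are null of size
$(\la_1\la_2)^{1/2}/\la_0$.

\smallskip\noindent
(iv) \emph{The terms $B\psi$ in the Dirac equation.} Apply \eqref{Spinor}
with $(\omega',\omega) = (\omega_0,\omega_2)$ and
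$\mathsf a = \widehat A(\xi_1)$, so that $\mathsf a\cdot\omega_1 = 0$. The
pieces are null of size $(\la_2/\la_0)^{1/2}$.

\smallskip
In \eqref{Leading} it remains to consider (i) and (iv) with
$\la_1 = \nu$ and $s_0 = s_2$. In this case
$\abs{\Omega - 2r_0} \sim \la$, and by \eqref{Resonance},
\[
  r_0(\omega_0 - \omega_2) = -r_1(\omega_1 - \omega_2)
  - \frac{r_1r_2\abs{\omega_1 - \omega_2}^2}{\Omega - 2r_0}\,\omega_2 .
\]
Hence the last term of \eqref{Spinor} is null of size $\nu/\la$. What is
left of the symbol of \eqref{Leading} is
$\widehat A(\xi_1)\cdot(\omega_2 - \omega_1)$ times a bounded function of
$(\xi_0,\xi_2)$ which is smooth on the scale $\la$. After composition with
the projections $\Proj(\xi_2)$ and $\Pi(\omega_2)$, which fix the input,
this function vanishes for $\xi_0 = \xi_2$. It therefore has size
$\nu/\la$.
\end{proof}

Write $\cH^n = \dot H^1 \cap \dot H^n$ and
$\langle\la\rangle = \max(1,\la)$. By a \emph{weight} we mean a bounded
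positive sequence $\mathsf w(\la)$ with
$2^{-1/4} \le \mathsf w(2\la)/\mathsf w(\la) \le 4$.

\begin{theorem}\label{ReducedTheorem}
Let $U(0) \in \cH^3$ have sufficiently small $\dot H^1$ norm.
\begin{itemize}
\item[(a)] \textbf{(Global existence and uniqueness)} The system
\eqref{Reduced} has a unique solution with $U \in C(\R,\cH^3)$ and
$w \in C(\R,\dot H^1)$. In fact
$V \in C(\R,\cH^3) \cap C^1(\R,\dot H^1)$.
\item[(b)] \textbf{(A priori bounds)} Uniformly over all weights,
\[
  \sum_\la \mathsf w(\la)^2\la^2\norm{U_\la}_{L^\infty L^2}^2
  \lesssim \sum_\la \mathsf w(\la)^2\la^2\norm{U_\la(0)}_{L^2}^2 .
\]
Also $\sum_\la\norm{w_\la}_{L^1L^\infty}
\lesssim \norm{U(0)}_{\dot H^1}^2$.
\item[(c)] \textbf{(Weak Lipschitz dependence)} Any two such solutions
satisfy
\[
  \sup_{\abs t \le 1} \la\norm{(U - U')_\la(t)}_{L^2}
  \lesssim \langle\la\rangle^{1/4}\norm{(U - U')(0)}_{\dot H^1}.
\]
\item[(d)] \textbf{(Higher regularity)} If $U(0) \in \cH^n$, then
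$V \in C(\R,\cH^n)$. If this holds for all $n$, then $V$ is smooth.
\end{itemize}
\end{theorem}

We first check that this implies Theorem \ref{MainTheorem}.

\begin{proposition}
For regular solutions with small $\HH^1$ norm, \eqref{YMD} in the Coulomb
gauge is equivalent to \eqref{Reduced}.
\end{proposition}

\begin{proof}
We have derived \eqref{Reduced} from \eqref{YMD}. Conversely, assume
\eqref{Elliptic} and \eqref{Evolution}, with $E = e + \nabla f$. By
\eqref{Elliptic}, the field $E + \nabla A_0 + [A,A_0]$ is divergence free.
So it equals its own projection, which is $\partial_tA$. Thus
$E_k = F_{0k}$, and the Gauss law holds.

The field $\DD_0E_l - \DD_kF_{kl} - J^l$ lies in $L^2$ at each time and is
annihilated by $\Proj$. It therefore equals $\partial_l p$ for some
$p \in \dot H^1$. By the Gauss law, \eqref{Conservation} and the identity
$\DD_l\DD_kF_{kl} = 0$, we have $\DD_l\partial_lp = 0$. Since
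$\dot H^1 \subset L^4$, this gives
$\norm{\nabla p}_{L^2} \lesssim \norm{A}_{L^4}\norm{\nabla p}_{L^2}$. Hence
$p = 0$.
\end{proof}

Parts (a) and (b) of Theorem \ref{MainTheorem} now follow, using the
weights $\min(\la,n)^{\sigma-1}$ with $n \to \infty$.

For part (c), take a sequence of regular data which converges in
$\mathbf B$. Apply Theorem \ref{ReducedTheorem}(b) with the weights
$\min(1,\la/n)$ and $\min(1,(n\la)^{-1/4})$. This shows that the part of
the solutions outside $1/n \le \abs\xi \le n$ tends to zero in
$L^\infty\dot H^1$ as $n \to \infty$, uniformly along the sequence. By
Theorem \ref{ReducedTheorem}(c), the solutions are then Cauchy in
$C([-1,1],\dot H^1)$. By \eqref{Scaling} the same is true on any bounded
interval. As regular data are dense, this defines the extension, and a
diagonal argument shows that it is continuous. The map $U \mapsto w$ is
continuous on $\dot H^1$ (section \ref{Local}). So $A_\mu,\Phi$ converge in
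$L^4$, $F_{\mu\nu},\DD_\mu\Phi$ in $L^2$ and $\psi$ in $L^{8/3}$, and we
may pass to the limit in \eqref{YMD}. The bounds are preserved by lower
semicontinuity.

\section{Proof of Theorem \ref{ReducedTheorem}}

We begin by listing the estimates. In all of them, $u$ is assumed to vanish
outside a bounded time interval, on which the constants do not depend.

Let $\cB$ be a low-high piece of size $1$. Suppose that $v$ has the low
frequency $\nu$, and that the output has frequency $\la$. Let
$v = v' + v''$ be any splitting into functions of frequency $\nu$. If $\cB$
is null, then
\begin{equation}\label{LH1}
  \norm{\cB(v,u)}_{N^\sharp} \lesssim
  \bigl(\norm{v}_S + \norm{v'}_Z\bigr)\norm{u}_S
  + (\la/\nu)^{1/2}\norm{v''}_S\,\rho_\nu(u).
\end{equation}
If $s_0 \ne s_2$, then
\begin{equation}\label{LH2}
  \norm{\cB(v,u)}_N \lesssim
  \bigl((\nu/\la)^{1/2}\norm{v}_S + \norm{v}_Z\bigr)\norm{u}_S .
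\end{equation}
Without either hypothesis,
\begin{align}
  \label{LH3}
  \norm{\cB(v,u)}_{N^\sharp} &\lesssim \norm{v'}_{L^1L^\infty}\norm{u}_Y
   + (\la/\nu)^{1/2}\norm{v''}_W\,\rho_\nu(u), \\
  \label{LH4}
  \norm{\cB(v,u)}_{N^\sharp} &\lesssim (\nu/\la)^{1/2}\norm{v}_Y\norm{u}_W,\\
  \label{LH5}
  \norm{\cB(v,u)}_{\cZ} &\lesssim (\nu/\la)^{1/4}
   \bigl(\norm{\cB(v,u)}_{N^\sharp} + \norm{v}_Y\norm{u}_Y\bigr).
\end{align}

Next let $\cB$ be a high-high piece of size $\La/\mu$. Assume either that
it is null, or that at least one input is measured in $W$. Then
\begin{subequations}\label{HH}
\begin{align}
  \label{HH1}
  \norm{\cB(v,u)}_N &\lesssim (\mu/\La)^{1/2}
   \bigl(\rho_\mu(v)\norm{u} + \norm{v}\rho_\mu(u)\bigr), \\
  \label{HH2}
  \norm{\cB(v,u)}_{\cZ} &\lesssim \rho_\mu(v)\rho_\mu(u).
\end{align}
\end{subequations}

For the elliptic equations we have the following, proved in section
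\ref{EllipticSection}.

\begin{lemma}\label{EllipticLemma}
Let $\cB$ have size $\La/\la_0^2$. If it is low-high, with frequencies
$\nu$ and $\la$ as above, then
\[
  \norm{\cB(v,u)}_W + \norm{\cB(v,u)}_{L^1L^\infty}
  \lesssim (\nu/\la)^{1/2}\norm{v}_Y\norm{u}_Y .
\]
If it is high-high, then \eqref{HH} holds with $W$ in place of $N$ and
$L^1L^\infty$ in place of $\cZ$.
\end{lemma}

The term $\norm{v}_S$ in \eqref{LH1} is only square summable in $\nu$. For
this reason $a_\la$ has to be kept in the linear operator. The next result
is proved in section \ref{Paradifferential}.

\begin{proposition}\label{Linear}
Let $A = A^+ + A^-$, where $A^+$ is divergence free with values in
$\g \otimes \C$, and $A^- = \overline{A^+}$. Assume that
\[
  \Bigl(\sum_\nu\norm{A_\nu^\pm}_S^2\Bigr)^{1/2}
  + \sum_\nu\norm{A_\nu^\pm}_Z \le \eta
\]
with $\eta$ sufficiently small. Let $I \ni 0$ be a compact interval. Let
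$F \in L^1L^2$ be supported in $I$, and let $u \in C(\R,L^2)$, both of
frequency $\la$. If
\[
  Lu + \one_I\sum_{\nu \le 2^{-10}\la} a_\la(A_\nu)u = F,
\]
then $\norm{u}_S \lesssim \la\norm{u(0)}_{L^2} + \norm{F}_N$, uniformly in
$I$ and $\la$.
\end{proposition}

We now deduce parts (a), (b) and (c) of the theorem, and then prove
(\ref{LH1}--\ref{HH}).

\subsection{Proof of parts (a) and (b)}\label{Apriori}

By section \ref{Local} there is a unique local solution. It can be
continued as long as $U$ stays small in $\dot H^1$ and bounded in
$\dot H^3$. So it is enough to prove (b) on any interval $I = [-T,T]$ of
existence.

Extend $U$ outside $I$ as a continuous solution of $LU = 0$, and extend $w$
by zero. Then \eqref{Reduced} holds on $\R$ with the right hand sides
multiplied by $\one_I$. In each piece we attach this factor to the input of
higher frequency. Set
\begin{gather*}
  c_\la = \norm{U_\la}_S + \norm{w_\la}_W, \qquad
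  \mathsf z_\la = \norm{U_\la}_Z + \norm{w_\la}_{L^1L^\infty}, \\
  \eta(T) = \norm{c_\la}_{\ell^2} + \norm{\mathsf z_\la}_{\ell^1}.
\end{gather*}
We show in section \ref{Local} that $\eta$ is finite and continuous, and
that $\eta(0+) \lesssim \norm{U(0)}_{\dot H^1}$.

Suppose $\eta = \eta(T)$ is small, and apply Proposition \ref{Linear} to
$U_\la$. By Lemma \ref{Structure}, the low-high pieces of $\cN$ which
remain on the right are covered by \eqref{LH1}, with an extra factor
$(\nu/\la)^{1/2}$, or by \eqref{LH2}. Those of $\cC$ are covered by
\eqref{LH3} and \eqref{LH4}. Taking $v'' = 0$, we see that each has $N$
norm
\[
  \lesssim \bigl((\nu/\la)^{1/2}c_\nu + \mathsf z_\nu\bigr)c_{\la'},
  \qquad \la' \sim \la .
\]
For the high-high pieces we use \eqref{HH1}, and for $w_\la$ we use Lemma
\ref{EllipticLemma}. The result is
\begin{equation}\label{cBound}
  c_\la \lesssim \la\norm{U_\la(0)}_{L^2}
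  + \eta\sum_{\La \gtrsim \la}(\la/\La)^{1/2}c_\La .
\end{equation}
Similarly, \eqref{LH5} combined with \eqref{LH1}, \eqref{LH3} and
\eqref{LH4}, together with \eqref{HH2} and Lemma \ref{EllipticLemma}, gives
\begin{multline}\label{zSum}
  \sum_\la \mathsf z_\la \lesssim
  \sum_{\nu \lesssim \la}(\nu/\la)^{1/4}(c_\nu + \mathsf z_\nu)c_\la \\
  + \sum_{\La \sim \La'}\sum_{\mu \lesssim \La}
    \rho_\mu(V_\La)\rho_\mu(V_{\La'}) \lesssim \eta^2 .
\end{multline}
The sum over $\mu$ converges because of \eqref{rho}. This is where the
endpoint estimate is essential.

By Schur's test, $\eta \lesssim \norm{U(0)}_{\dot H^1} + \eta^2$. By
continuity, $\eta(T) \lesssim \norm{U(0)}_{\dot H^1}$ for all $T$. Now
multiply \eqref{cBound} by a weight, take the $\ell^2$ norm, and absorb the
last term, which is finite since weights are bounded. Together with
\eqref{zSum} this proves (b), and hence (a).

\subsection{Proof of part (c)}

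Take $I = [-1,1]$ and extend the two solutions as above. Let $\eta$ be a
small common bound for their norms $\eta(1)$. The difference
$\delta V = V - V'$ satisfies, on $I$,
\[
  L\,\delta U = \cN(U + U',\delta U) + \cC(\delta w,V) + \cC(w',\delta V),
  \qquad \delta w = \cG(V + V',\delta V).
\]
Call a piece of the first equation \emph{exceptional} if it is low-high and
its low frequency input is a component of $\delta V$. Let
$\mathfrak h_\la$ be the sum of the $N^\sharp$ norms of the exceptional
pieces with output frequency $\la$. Put
\[
  \gamma_\la = \norm{\delta U_\la}_S + \norm{\delta w_\la}_W, \qquad
  \cD = \sup_\la \langle\la\rangle^{-1/4}(\gamma_\la + \mathfrak h_\la).
\]
By \eqref{Bernstein},
$\norm{\delta V_\nu}_{L^1(I,L^\infty)} \lesssim \nu\gamma_\nu$. So by
\eqref{L1L2}, the inputs with $\nu \le 1$ contribute
$O(\eta\sup_{\nu \le 1}\gamma_\nu)$ to $\mathfrak h_\la$. There are
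$O(\log\langle\la\rangle)$ other exceptional pieces, each of bounded norm.
Thus $\cD < \infty$.

Apply Proposition \ref{Linear} with the connection $(A + A')/2$. Arguing as
for \eqref{cBound}, we get
\begin{equation}\label{gammaBound}
  \gamma_\la \lesssim \norm{\delta U(0)}_{\dot H^1} + \mathfrak h_\la
  + \eta\sum_\La\min\Bigl(\frac\la\La,\frac\La\la\Bigr)^{1/2}\gamma_\La .
\end{equation}
The last term is $O(\eta\langle\la\rangle^{1/4}\cD)$. We claim that
$\mathfrak h_\la$ obeys the same bound. Then
$\cD \lesssim \norm{\delta U(0)}_{\dot H^1} + \eta\cD$, which proves (c).

Fix $\la$. Only the inputs $\delta V_\nu$ with
$1 < \nu \le 2^{-10}\la$ remain to be considered. Split
$\delta V_\nu = v'_\nu + v''_\nu$, where $v''_\nu$ is generated by the
pieces in the equations for $\delta V_\nu$ in which $\delta V$ enters at a
frequency $\La > \la$. More precisely, the $w$ component of $v''_\nu$ is
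the sum of these pieces of $\cG$. Its $U$ component solves the half-wave
equation with zero data and these pieces of $\cN$ and $\cC$ as source.

All such pieces are high-high. By \eqref{HH1}, Lemma \ref{EllipticLemma},
Proposition \ref{Linear} with $A = 0$, and \eqref{rho},
\[
  \Bigl(\sum_\nu \frac\la\nu\norm{v''_\nu}^2\Bigr)^{1/2}
  \lesssim \eta\sum_{\La > \la}(\la/\La)^{1/2}\gamma_\La
  \lesssim \la^{1/4}\cD .
\]

Next we sum over $\nu$ the norms of $v'_\nu$ in $Z$, respectively
$L^1L^\infty$. By \eqref{HH2}, Lemma \ref{EllipticLemma} and \eqref{rho},
the remaining high-high pieces contribute
$O(\eta\sum_{1 \lesssim \La \le \la}\gamma_\La)$. By \eqref{L1L2}, the
exceptional pieces contribute
$O(\sum_{1 < \nu \le \la}\mathfrak h_\nu)$. By \eqref{LH5} and Lemma
\ref{EllipticLemma}, the other low-high pieces contribute
$O(\eta\nu^{1/4}\cD)$ for each $\nu$. The total is $O(\la^{1/4}\cD)$, and
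so is $\sum_{1 < \nu \le \la}\gamma_\nu$.

Insert these bounds in \eqref{LH1}, \eqref{LH3} and \eqref{LH4}. For the
terms containing $v''_\nu$, use the Cauchy-Schwarz inequality in $\nu$ and
\eqref{rho}. Since the high frequency input has norm $O(\eta)$, the claim
follows.

\subsection{Decomposition by angle}\label{Angular}

Let $T^\theta$ denote any sum of $O(1)$ pieces with symbols
\begin{equation}\label{Ttheta}
  \mathsf n(\xi_1,\xi_2)\,
  \mathsf g\Bigl(\frac{\omega_0 - \omega_1}{\theta},
  \frac{\omega_2 - \omega_1}{\theta}\Bigr),
\end{equation}
where $\mathsf n$ has size $1$ and $\mathsf g$ lies in a fixed bounded
subset of $C_c^\infty(\R^8)$. Every piece of size $1$ has the form $T^1$.

\begin{lemma}\label{FixedTime}
Let $R = 1/(\mu\theta)$ and $\ph \lesssim \theta$. At each fixed time,
\begin{align}
  \label{T1}
  \norm{T^\theta(v,u)}_{L^2} &\lesssim M_\theta(v)\norm{u}_{L^2}, \\
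  \label{T2}
  \norm{T^\theta(v,u)}_{L^2} &\lesssim \mu\theta^{1/2}
   \min\bigl(m_R(v)\norm{u}_{L^2},\ \norm{v}_{L^2}m_R(u)\bigr), \\
  \label{T3}
  M_\ph(T^\theta(v,u)) &\lesssim
   M_\theta(v)\,\la_0\ph^{1/2}m_{1/(\la_0\ph)}(u), \\
  \label{T4}
  M_\ph(T^\theta(v,u)) &\lesssim \mu^2\theta\,m_R(v)m_R(u)
   \qquad \text{if } \la_0 \sim \mu .
\end{align}
\end{lemma}

\begin{proof}
All the norms are translation invariant, so we may replace $\mathsf n$ by a
product of cutoffs to the three annuli. Insert
$\sum_\kappa p_\kappa(\omega_1)$. On the support of each term, all three
$\omega_a$ are within $O(\theta)$ of $\kappa$, and we insert corresponding
cutoffs. Then expand $\mathsf g$ as a Fourier integral. This reduces
matters to operators
\[
  \sum_\kappa q_0^\kappa(D)\bigl[q_1^\kappa(D)v \cdot q_2^\kappa(D)u\bigr],
\]
where $q_a^\kappa$ is a cap multiplier at scale $(\la_a,\theta)$. The
bounds of these multipliers grow polynomially in the Fourier variable,
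which is harmless because $\widehat{\mathsf g}$ decays rapidly.

Pair the output with an $L^2$ function, and call the three localized factors
$u_0^\kappa,u_1^\kappa,u_2^\kappa$. Their $L^2$ norms are square summable
in $\kappa$, which gives \eqref{T1}. Now let $a$ be the index of the lowest
frequency. Apply \eqref{Kernel} to a kernel which reproduces $u_a^\kappa$.
For $b \ne a$ this gives
\[
  \norm{u_a^\kappa}_{L^\infty} \lesssim \mu\theta^{1/2}m_R(u_a^\kappa),
  \qquad
  \norm{u_a^\kappa u_b^\kappa}_{L^2}
  \lesssim \mu\theta^{1/2}\norm{u_a^\kappa}_{L^2}\,m_R(u_b^\kappa).
\]
Cap multipliers are bounded in the norm $m_R$, so \eqref{T2} follows.

If $\ph \lesssim \theta$, only $O(1)$ values of $\kappa$ contribute to a
given cap of radius $\ph$ in the output. Then \eqref{T3} follows from
\eqref{Kernel} at scale $(\la_0,\ph)$. Finally, \eqref{T4} follows from the
Cauchy-Schwarz inequality and \eqref{Kernel} at scale $(\la_0,\theta)$.
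\end{proof}

Put $\Theta^2 = \abs{\omega_0 - \omega_1}^2 + \abs{\omega_2 - \omega_1}^2$
and $\chi_\theta = \chi(\Theta/4\theta) - \chi(\Theta/2\theta)$. Then
$\sum_\theta\chi_\theta = 1$ where $\Theta > 0$, and $\Theta \sim \theta$
on the support of $\chi_\theta$. If $\cB$ is null of size $K$, inserting
these cutoffs gives
\[
  \cB = \sum_\theta K\theta\,T^\theta .
\]
The first identity in \eqref{Resonance} shows that
$\abs\Omega \gtrsim \mu\Theta^2$. We fix $c \le 2^{-7}$ so that
$\abs\Omega \ge 6c\mu\theta^2$ on the support of $\chi_\theta$.

If $\theta$ is below a small constant, the second identity in
\eqref{Resonance} gives $\abs\Omega \ll \La$. Apply the first identity with
$a$ the index of the lowest frequency. It then yields the upper bound
$\abs\Omega \lesssim \mu\theta^2$.

Let $j = c\mu\theta^2$, and write
$K\theta T^\theta(v,u) = F_\theta^1 + F_\theta^2 + F_\theta^3$, where
\begin{gather*}
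  F_\theta^1 = K\theta T^\theta(Q_{\ge j}v,u), \qquad
  F_\theta^2 = K\theta T^\theta(Q_{<j}v,Q_{\ge j}u), \\
  F_\theta^3 = K\theta T^\theta(Q_{<j}v,Q_{<j}u).
\end{gather*}
The modulations of $F_\theta^3$ lie within $4j$ of $-\Omega$. So they avoid
$(-2j,2j)$, and for small $\theta$ they are $O(j)$. Using \eqref{HighMod}
for the test function, we conclude that
\begin{equation}\label{F3}
  \norm{F_\theta^3}_N \lesssim \la_0j^{-1/2}\norm{F_\theta^3}_{L^2L^2},
  \qquad
  z_\ph(F_\theta^3) = 0 \text{ unless } \ph \lesssim \theta .
\end{equation}
Finally, if $u$ has frequency $\la$, then \eqref{HighMod} gives, for any
$R$,
\begin{equation}\label{LowMod}
  \norm{m_R(Q_{<j}u)}_{L^2_t} \lesssim \norm{m_R(u)}_{L^2_t}
  + R^{-1}j^{-1/2}\la^{-1}\norm{u}_S .
\end{equation}
For $R = 1/(\mu\theta)$, the right hand side is
$\lesssim \la^{-1/2}\rho_{\mu,\theta}(u)$.

\subsection{Proof of \eqref{LH1}}

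Here $K = 1$ and $\mu = \nu$. By \eqref{Bernstein} and \eqref{LowMod},
\begin{equation}\label{Sector}
  \norm{M_\theta(Q_{<j}v)}_{L^2_t} \lesssim (\nu\theta)^{1/2}\norm{v}_S .
\end{equation}
In $F_\theta^1$ we use \eqref{T1} for $v'$, and \eqref{T2} and
\eqref{HighMod} for $v''$. This gives
\begin{multline}\label{F1LH}
  \la\norm{F_\theta^1}_{L^1L^2} \lesssim
  \theta\norm{M_\theta(Q_{\ge j}v')}_{L^1_t}\norm{u}_S \\
  + \theta^{1/2}(\la/\nu)^{1/2}\norm{v''}_S\,\rho_{\nu,\theta}(u).
\end{multline}
The sum over $\theta$ is bounded by the right hand side of \eqref{LH1}. It
therefore suffices to prove
\begin{equation}\label{F23LH}
  \norm{F_\theta^2}_{N^\sharp} + \norm{F_\theta^3}_{N^\sharp}
  \lesssim \theta^{1/2}\norm{v}_S\norm{u}_S .
\end{equation}
Normalize $\norm{v}_S = \norm{u}_S = 1$. By \eqref{T1}, \eqref{Sector} and
\eqref{HighMod},
\[
  \la\norm{F_\theta^2}_{L^1L^2} + \la j^{-1/2}\norm{F_\theta^3}_{L^2L^2}
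  \lesssim \theta(\nu\theta)^{1/2}j^{-1/2} \sim \theta^{1/2}.
\]
By \eqref{L1L2} and \eqref{F3}, only $z_\ph(F_\theta^3)$ with
$\ph \lesssim \theta$ is left. Use \eqref{zBound}, \eqref{T3},
\eqref{Sector}, and \eqref{LowMod} with $R = 1/(\la\ph)$. Since
$\theta\nu^{1/2} \sim j^{1/2}$, we find
\[
  z_\ph(F_\theta^3) \lesssim
  \frac{\ph\,(j\theta)^{1/2}\la\ph^{1/2}}{\max(\la\ph^2,j)}
  \bigl(\la^{-1/2} + \ph j^{-1/2}\bigr)
  = (\ph\theta)^{1/2}\,
  \frac{(\la\ph^2j)^{1/2} + \la\ph^2}{\max(\la\ph^2,j)} .
\]
The last fraction is at most $2$, and \eqref{F23LH} follows.

\subsection{Proof of \eqref{LH2}}

If $s_0 \ne s_2$, then $\abs\Omega \ge \la/16 \ge 6c\la$. Split
$\cB(v,u)$ into three terms as above, but with $j = c\la$ and without
angular cutoffs. The first satisfies
\[
  \la\norm{F^1}_{L^1L^2} \lesssim
  \norm{Q_{\ge c\la}Q_{\ge c\nu}v}_{L^1L^\infty}\norm{u}_S
  \lesssim \norm{v}_Z\norm{u}_S .
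\]
The other two have $N$ norm
$\lesssim j^{-1/2}\norm{Q_{<j}v}_{L^2L^\infty}\norm{u}_S$. By
\eqref{SmallR} and \eqref{LowMod}, this is
$\lesssim (\nu/\la)^{1/2}\norm{v}_S\norm{u}_S$.

\subsection{Proof of \eqref{LH3}, \eqref{LH4} and \eqref{LH5}}

For the first two we estimate $\la\norm{\cB}_{L^1L^2}$ and apply
\eqref{L1L2}. In \eqref{LH3}, the term with $v'$ is handled by H\"older's
inequality. For $v''$, \eqref{T2} with $\theta = 1$ gives the bound
$\la\nu\norm{v''}_{L^2L^2}\norm{m_{1/\nu}(u)}_{L^2_t}$, as required. For
\eqref{LH4}, place $v$ in $L^2L^\infty$ and $u$ in $L^2L^2$.

For \eqref{LH5}, use \eqref{zBound} with $j = 0$ and \eqref{T3} with
$\theta = 1$. This gives
\[
  z_\ph(\cB(v,u)) \lesssim \ph^{-1/2}(\nu/\la)^{1/2}\norm{v}_Y\norm{u}_Y .
\]
Sum this over $\ph \ge (\nu/\la)^{1/2}$. For smaller $\ph$ use
$z_\ph \le \ph^{1/2}\norm{\cdot}_{N^\sharp}$.

\subsection{Proof of \eqref{HH}}

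Suppose first that $\cB$ is null, with $K = \La/\mu$. By \eqref{T2},
\eqref{HighMod} and \eqref{LowMod},
\begin{align*}
  \mu\norm{F_\theta^1}_{L^1L^2}
  &\lesssim \theta^{1/2}(\mu/\La)^{1/2}\norm{v}_S\,\rho_{\mu,\theta}(u), \\
  \mu\norm{F_\theta^2}_{L^1L^2} + \mu j^{-1/2}\norm{F_\theta^3}_{L^2L^2}
  &\lesssim \theta^{1/2}(\mu/\La)^{1/2}\rho_{\mu,\theta}(v)\norm{u}_S .
\end{align*}
Summing over $\theta$ gives \eqref{HH1}. Since
$(\mu/\La)^{1/2}\norm{v} \lesssim \rho_\mu(v)$, and likewise for $u$, it
also gives \eqref{HH2} for the terms $F_\theta^1$ and $F_\theta^2$. By
\eqref{F3}, \eqref{zBound}, \eqref{T4} and \eqref{LowMod},
\[
  \norm{F_\theta^3}_{\cZ} \lesssim \sum_{\ph \lesssim \theta}
  \frac\ph j \cdot \frac{\La\theta}{\mu} \cdot \frac{\mu^2\theta}{\La}\,
  \rho_{\mu,\theta}(v)\rho_{\mu,\theta}(u)
  \lesssim \theta\,\rho_{\mu,\theta}(v)\rho_{\mu,\theta}(u).
\]
The sum over $\theta$ is $\lesssim \rho_\mu(v)\rho_\mu(u)$.

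Suppose instead that one input, say $v$, is measured in $W$. By \eqref{T2}
with $\theta = 1$,
\[
  \mu\norm{\cB(v,u)}_{L^1L^2}
  \lesssim \La\mu\norm{v}_{L^2L^2}\norm{m_{1/\mu}(u)}_{L^2_t}
  \lesssim (\mu/\La)\norm{v}_W\,\rho_\mu(u).
\]
Both estimates now follow from \eqref{L1L2}.

\section{The paradifferential equation}\label{Paradifferential}

In this section we prove Proposition \ref{Linear}. By scaling we may take
$\la = 1$, and we fix the sign of $u$. Norms of operators are taken on
$L^2(\R^4)$. For a family of operators we write
$\wt X(t) = e^{itH}X(t)e^{-itH}$. For a multi-index $\gamma$,
$\operatorname{ad}^\gamma X$ denotes the iterated commutator of $X$ with
the coordinates $x_k$. Only $\abs\gamma \le 24$ will occur.

\subsection{Reduction to the oscillating part}

The operator $a_1(A_\nu)$ is a sum of null pieces of size $1$. Decompose it
as in section \ref{Angular}, and for dyadic $j$ let
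\[
  b_j(t) = \sum \theta\,T^\theta\bigl(Q_{<j}A_\nu^{\pm}(t),\,\cdot\,\bigr),
  \qquad b = \sum_j b_j .
\]
The first sum is over both signs and all $(\nu,\theta)$ with
\[
  c\nu\theta^2 = j, \qquad \abs I^{-1} < \nu \le 2^{-10}, \qquad
  \theta \ge \nu^{1/100}.
\]
Only finitely many $b_j$ are nonzero. Our bounds will not depend on their
number.

The rest of $\sum_\nu a_1(A_\nu)$, applied to $\one_Iu$, has $N$ norm
$O(\eta\norm{u}_S)$. Indeed, the frequencies $\nu \le \abs I^{-1}$ are
$O(\eta)$ in $L^1(I,L^\infty)$, by \eqref{Bernstein}. The terms with
$Q_{\ge j}A_\nu^\pm$ are summed using \eqref{F1LH} with $v'' = 0$. The
remaining terms have $\theta < \nu^{1/100}$, and are summed using
\eqref{F23LH}.

It is therefore enough to prove, for functions of frequency one, that
\begin{equation}\label{bEstimate}
  \norm{u}_S \lesssim \norm{u(0)}_{L^2} + \norm{(L + b)u}_N
\end{equation}
whenever $(L + b)u \in L^1L^2$. To see this, note that the case $A = 0$ of
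\eqref{bEstimate} shows that the function $u$ in Proposition \ref{Linear}
has finite $S$ norm. On $I$ it agrees with a solution $u'$ of
$(L + b)u' = F'$, where $\norm{F'}_N \le \norm{F}_N + C\eta\norm{u}_S$.
Outside $I$ it is a free wave. So $\norm{u}_S \lesssim \norm{u'}_S$, and
the error can be absorbed.

The operators $b_j$ have three properties. First, they are skew-adjoint.
Taking the adjoint exchanges $\xi_0$ and $\xi_2$, and replaces
$(s_1,\xi_1)$ by $(-s_1,-\xi_1)$, which leaves $\Theta$ unchanged.
Moreover $\widehat A(\xi_1)\cdot\xi_0 = \widehat A(\xi_1)\cdot\xi_2$, and
$\g$ acts by skew-adjoint matrices.

Second, $\wt b_j$ has no time frequencies in $(-2j,2j)$, since
$\abs\Omega \ge 6j$.

Third, let $\mathfrak b_j(t) = \sum\theta M_\theta(Q_{<j}A_\nu^\pm(t))$,
with the same range of summation. By \eqref{Sector},
\begin{equation}\label{dj}
  \norm{\mathfrak b_j}_{L^2_t} = j^{1/2}d_j \quad\text{with}\quad
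  \norm{d_j}_{\ell^2} \lesssim \eta .
\end{equation}
We claim that
\begin{equation}\label{Commutators}
  \norm{\operatorname{ad}^\gamma(e^{-irH}b_j(t)e^{irH})}
  \lesssim \bigl(j^{-1/50}(1 + j\abs r)\bigr)^{\abs\gamma}\mathfrak b_j(t).
\end{equation}
The conjugation multiplies the symbol by
$e^{-irs(\abs{\xi_0} - \abs{\xi_2})}$. A commutator differentiates the
symbol in $\xi_2$, with $\xi_1$ fixed. Each derivative of
$\abs{\xi_0} - \abs{\xi_2}$ has size $\nu$. A derivative of the explicit
symbol of $T^\theta$ is $\theta^{-1}$ times a symbol of the same type.
Thus, by \eqref{T1}, each commutator costs a factor
$\theta^{-1} + \nu\abs r \lesssim \theta^{-2}(1 + j\abs r)$. Since
$\theta \ge j^{1/100}$, this proves \eqref{Commutators}.

\subsection{The gauge transformation}

Define
\[
  \Psi_j(t) = \int\mathsf k(jr)\,e^{-irH}b_j(t - r)e^{irH}\,dr .
\]
This operator is skew-adjoint, and $\partial_t\wt\Psi_j = \wt b_j$ by the
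second property above. By \eqref{dj} and \eqref{Commutators},
\begin{equation}\label{Psi}
  \norm{\Psi_j}_{L^2_t} \lesssim j^{-1/2}d_j, \qquad
  \sup_t\norm{\operatorname{ad}^\gamma\Psi_j(t)}
  \lesssim j^{-\abs\gamma/50}.
\end{equation}
Put $O_j = e^{-\Psi_j}O_{j/2}$, starting from the identity for very small
$j$, and let $O$ be the full product. Each $O_j(t)$ is unitary. It is the
identity on functions whose Fourier transform vanishes on
$1/8 \le \abs\xi \le 8$.

\begin{lemma}\label{Gauge}
The family $O$ has the following properties.
\begin{itemize}
\item[(i)] $(\partial_t\wt O)\wt O^* = -\wt b + \mathsf r$, with
$\norm{\mathsf r}_{L^1_t} \lesssim \eta^2$.
\item[(ii)] Multiplication by $O$ is bounded on $\cE$.
\item[(iii)] If $\tau = \abs{t - t'} \ge 1$, then
\[
  O(t)e^{-i(t-t')H}O(t')^* = X_1e^{-i(t-t')H}X_2,
\]
where $X_1,X_2$ are unitary, equal the identity outside
$1/8 \le \abs\xi \le 8$, and satisfy
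$\norm{\operatorname{ad}^\gamma X_i} \lesssim \tau^{\abs\gamma/50}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The operators $\varpi_j = (\partial_t\wt O_j)\wt O_j^*$ satisfy
\[
  \varpi_j = -\int_0^1e^{-r\wt\Psi_j}\,\wt b_j\,e^{r\wt\Psi_j}\,dr
  + e^{-\wt\Psi_j}\varpi_{j/2}\,e^{\wt\Psi_j}.
\]
By unitarity, $\norm{\varpi_j} \le \sum_{j' \le j}\norm{b_{j'}}$. Hence
\[
  \norm{\varpi_j - \varpi_{j/2} + \wt b_j}
  \lesssim \norm{\Psi_j}\sum_{j' \le j}\norm{b_{j'}} .
\]
Sum over $j$ and integrate in time. By \eqref{dj} and \eqref{Psi}, the
result is $\lesssim \sum_{j' \le j}(j'/j)^{1/2}d_{j'}d_j \lesssim \eta^2$.

\smallskip
(ii) By telescoping the product,
\[
  \norm{\wt O(t + h) - \wt O(t)}
  \le \sum_j\norm{\wt\Psi_j(t + h) - \wt\Psi_j(t)} .
\]
The $L^2_t$ norm of the right hand side is
$\lesssim \sum_j\min(hj^{1/2},j^{-1/2})d_j \lesssim h^{1/2}$. This gives
(ii).

\smallskip
(iii) By Duhamel's formula and \eqref{Psi},
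$\norm{\operatorname{ad}^\gamma e^{r\Psi_j}} \lesssim j^{-\abs\gamma/50}$
for $\abs r \le 1$. Let $j_0 \sim 1/\tau$ and write $O = O_>O_{j_0}$. In
the Leibniz expansion of a commutator of $O_>$, the factors which receive
no commutator have norm one. Therefore
\[
  \norm{\operatorname{ad}^\gamma O_>}
  \lesssim \Bigl(\sum_{j > j_0}j^{-1/50}\Bigr)^{\abs\gamma}
  \lesssim \tau^{\abs\gamma/50}.
\]
For $j \le j_0$ put
\[
  G_j = O_j(t)e^{-i(t-t')H}O_j(t')^*e^{i(t-t')H}, \qquad
  \Psi_j' = e^{-i(t-t')H}\Psi_j(t')e^{i(t-t')H}.
\]
Then $\Psi_j(t) - \Psi_j'
= \int_{t'}^te^{-i(t-r)H}b_j(r)e^{i(t-r)H}\,dr$. By \eqref{Commutators} and
\eqref{dj},
\begin{equation}\label{Close}
  \norm{\operatorname{ad}^\gamma(\Psi_j(t) - \Psi_j')}
  \lesssim (\tau j)^{1/2}j^{-\abs\gamma/50}.
\end{equation}
By Duhamel's formula, $e^{-\Psi_j(t)}e^{\Psi_j'} - 1$ obeys the same bound.
Now
\[
  G_j - 1 = e^{-\Psi_j(t)}(G_{j/2} - 1)e^{\Psi_j'}
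  + \bigl(e^{-\Psi_j(t)}e^{\Psi_j'} - 1\bigr).
\]
We show by induction on $\abs\gamma$ that $G_j - 1$ also obeys the bound in
\eqref{Close}. If this is known for lower orders, the last identity gives
\[
  \norm{\operatorname{ad}^\gamma(G_j - 1)}
  \le \norm{\operatorname{ad}^\gamma(G_{j/2} - 1)}
  + C(\tau j)^{1/2}j^{-\abs\gamma/50}.
\]
The increments form a geometric series dominated by its last term, since
$\abs\gamma/50 < 1/2$. This completes the induction. Now take
$X_1 = O_>(t)G_{j_0}$ and $X_2 = O_>(t')^*$.
\end{proof}

\subsection{Proof of \eqref{bEstimate}}

Let $P$ be a smooth, real, radial cutoff to an annulus, equal to one for
$1/16 \le \abs\xi \le 16$. We show in the Appendix that Lemma
\ref{Gauge}(iii) implies
\begin{equation}\label{Homogeneous}
  \sum_{R \ge 1}\norm{m_R(O(t)e^{-itH}Pu_0)}_{L^2_t}^2
  \lesssim \norm{u_0}_{L^2}^2 .
\end{equation}
The radii $R < 1$ are controlled by \eqref{SmallR}. With Lemma
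\ref{Gauge}(ii), we get
$\norm{Oe^{-itH}u_0}_S \lesssim \norm{u_0}_{L^2}$ for $u_0$ of frequency
one.

Next let $F \in L^1L^2$ have frequency one, and put
$\mathcal TF(t) = \int_0^t\wt O^*\wt F\,dr$. We claim that
\begin{equation}\label{Inhomogeneous}
  \norm{Oe^{-itH}\mathcal TF}_S \lesssim \norm{F}_N .
\end{equation}
Let $G$ be an $L^2$-valued test function of $t$. Suppose there is a
positive measure $\mathfrak m$ of mass $O(1)$ such that
\begin{equation}\label{Control}
  \Bigl\lVert\int_{I'}G\,dt\Bigr\rVert_{L^2}^2 \le \mathfrak m(I')
  \quad\text{for all intervals } I' .
\end{equation}
Put $\wt g(r) = \int_r^\infty G$ for $r > 0$, and
$\wt g(r) = -\int_{-\infty}^rG$ for $r < 0$. Since
$\int\mathfrak m([r,r+h])\,dr \lesssim h$, we have
$\norm{g}_{\cE} \lesssim 1$. By Lemma \ref{Gauge}(ii),
\[
  \Bigl\lvert\int\ip{\mathcal TF}{G}\,dt\Bigr\rvert
  = \Bigl\lvert\int\ip{F}{Og}\,dr\Bigr\rvert \lesssim \norm{F}_N .
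\]
Condition \eqref{Control} holds in the following three cases.
\begin{itemize}
\item $G$ is a unit vector times a Dirac mass. Take $\mathfrak m$ to be
that mass.
\item $G = h^{-1/2}(G_0(t - h) - G_0(t))$ with
$\norm{G_0}_{L^2L^2} \le 1$. Take
$d\mathfrak m = 2(\norm{G_0(t-h)}_{L^2}^2 + \norm{G_0(t)}_{L^2}^2)\,dt$.
Indeed, after cancellation $\int_{I'}G$ involves one subinterval of
$I' - h$ and one of $I'$, each of length at most $h$.
\item $G = Pe^{itH}O^*\sum_{R \ge 1}R^{-1}\one_{\abs{x - y_R(t)} < R}G_R$,
with measurable centres $y_R$ and $\sum_R\norm{G_R}_{L^2L^2}^2 \le 1$. By
the dual of \eqref{Homogeneous}, we may take
$d\mathfrak m = C\sum_R\norm{G_R(t)}_{L^2}^2\,dt$.
\end{itemize}
The first two cases bound $e^{-itH}\mathcal TF$ in $\cE$, and hence also
$Oe^{-itH}\mathcal TF$. The third bounds the remaining part of the $S$
norm. This proves \eqref{Inhomogeneous}.

Finally, if $(L + b)u = F$, then Lemma \ref{Gauge}(i) gives
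\[
  \partial_t(\wt O^*\wt u) = \wt O^*(\wt F - \mathsf r\wt u).
\]
Therefore $\norm{u}_S \lesssim \norm{u(0)}_{L^2} + \norm{F}_N
+ \eta^2\norm{u}_{L^\infty L^2}$. The last norm is finite, because $b$ is
skew-adjoint, and so it can be absorbed. This proves \eqref{bEstimate} and
Proposition \ref{Linear}.

\section{Elliptic estimates}\label{EllipticSection}

It remains to prove Lemma \ref{EllipticLemma}, the local facts used in
section \ref{Apriori}, and part (d) of Theorem \ref{ReducedTheorem}. We
shall use that, by \eqref{T2}, any piece of size $K$ satisfies
\begin{equation}\label{Crude}
  \norm{\cB(v,u)}_{L^2} \lesssim K\mu^2\norm{v}_{L^2}\norm{u}_{L^2}.
\end{equation}

\subsection{Proof of Lemma \ref{EllipticLemma}}

By \eqref{Crude}, in all cases
\[
  \la_0\norm{\cB(v,u)}_{L^\infty L^2}
  \lesssim (\mu/\La)\norm{v}_Y\norm{u}_Y .
\]
A low-high piece has size $1/\la$. Place $v$ in $L^2L^\infty$, and $u$ in
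$L^\infty L^2$ or $L^2L^\infty$. This gives the bounds in $L^2L^2$ and
$L^1L^\infty$. For a high-high piece, \eqref{T2} and \eqref{T4} with
$\theta = 1$ give
\begin{align*}
  \mu^{3/2}\norm{\cB(v,u)}_{L^2L^2}
  &\lesssim \La\mu^{1/2}\norm{m_{1/\mu}(v)}_{L^2_t}\norm{u}_{L^\infty L^2}
   \lesssim (\mu/\La)^{1/2}\rho_\mu(v)\norm{u}, \\
  \norm{\cB(v,u)}_{L^1L^\infty}
  &\lesssim \La\norm{m_{1/\mu}(v)}_{L^2_t}\norm{m_{1/\mu}(u)}_{L^2_t}
   \lesssim \rho_\mu(v)\rho_\mu(u).
\end{align*}

\subsection{Local solutions and higher regularity}\label{Local}

Summing \eqref{Crude} over the pieces in Lemma \ref{Structure} gives, for
$n \ge 3$,
\begin{equation}\label{Critical}
  \norm{\cG(V,V')}_{\dot H^1} \lesssim \norm{V}_{\dot H^1}\norm{V'}_{\dot H^1}
\end{equation}
and
\begin{multline}\label{Tame}
  \norm{\cG(V,V')}_{\cH^{n+1}} + \norm{\cN(U,U')}_{\cH^n}
  + \norm{\cC(w,V')}_{\cH^n} \\
  \le C_n\bigl(\norm{V}_{\cH^3}\norm{V'}_{\cH^n}
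  + \norm{V}_{\cH^n}\norm{V'}_{\cH^3}\bigr).
\end{multline}
In \eqref{Critical} each piece gains a factor $\mu/\La$. In \eqref{Tame} we
use $\sum_\nu\nu^2\norm{V_\nu}_{L^2} \lesssim \norm{V}_{\cH^3}$, and the
high-high pieces gain at least $\mu/\La$. The same computation gives
\begin{equation}\label{Summable}
  \la\norm{P_\la(\cN(U,U) + \cC(w,V))}_{L^2}
  \lesssim \min(\la,\la^{-2})\norm{V}_{\cH^3}^2 .
\end{equation}

For given $U$, the equation $w = \cG(V,V)$ is linear in $w$; see
\eqref{Elliptic}. By \eqref{Critical} it has a unique solution in
$\dot H^1$ when $U$ is small in $\dot H^1$. This solution depends smoothly
on $U$, and $\norm{w}_{\dot H^1} \lesssim \norm{U}_{\dot H^1}^2$. By
\eqref{Tame} the same holds with $\cH^3$ in place of $\dot H^1$.

So for data which are small in $\cH^3$, the contraction principle applied
to the first equation in \eqref{Reduced} gives a unique solution for
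$\abs t \le 1$. The scaling \eqref{Scaling} makes the $\dot H^3$ norm as
small as we please, without changing the $\dot H^1$ norm. Hence smallness
in $\dot H^1$ suffices for local existence and uniqueness, and the lifespan
is bounded below in terms of the $\dot H^3$ norm. The equation shows that
$U$ is $C^1$ in time with values in $\dot H^1$, and so the same is true of
$w$.

Consider next the quantity $\eta(T)$ of section \ref{Apriori}. By
\eqref{Summable}, \eqref{L1L2} and Proposition \ref{Linear} with $A = 0$,
the norms of $U$ which it contains are finite and continuous in $T$. As
$T \to 0$ they tend to the norms of the free wave, whose $Z$ norms vanish.
For $w$ we use dominated convergence. This applies because the supremum of
$\la\norm{w_\la(t)}_{L^2}$ over a compact interval is square summable in
$\la$ and is $O(\la^{-2})$. The contribution of $w$ to $\eta(0+)$ is
$O(\norm{w(0)}_{\dot H^1})$.

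Finally, the gain of one derivative for $\cG$ in \eqref{Tame} shows, by
induction on $n$, that $\norm{w}_{\cH^n} \lesssim \norm{U}_{\cH^n}$. The
constant depends on $n$ and $\norm{U}_{\cH^3}$. By \eqref{Tame} again, the
right hand side of the equation for $U$ is bounded in $\cH^n$ by a multiple
of $\norm{U}_{\cH^n}$. By Gronwall's inequality, the Picard iterates stay
bounded in $\cH^n$ on each interval of local existence. So the solution is
locally bounded in $\cH^n$. By Duhamel's formula $U$ is continuous in that
space, and by \eqref{Tame} so is $w$. If this holds for all $n$, regularity
in time follows by differentiating \eqref{Reduced}. This proves part (d),
and completes the proof of Theorem \ref{ReducedTheorem}.

\section*{Appendix}

We prove \eqref{Homogeneous}, and then Theorem \ref{EndpointTheorem}. As in
the endpoint argument of Keel and Tao \cite{Ke-Ta}, the aim is to find a
gain in the interaction between different scales.

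Let $\one_1,\one_2$ be the indicators of two balls with radii
$R_1,R_2 \ge 1$, and let $\tau = \abs{t - t'} \ge 1$. By stationary phase,
the kernel of $e^{-i(t-t')H}P^2$ is
$O(\tau^{-3/2}(1 + \abs{\abs{x - y} - \tau})^{-2})$. A sphere meets a ball
of radius $R$ in a set of area $O(R^3)$. So Schur's test gives
\[
  \norm{\one_1e^{-i(t-t')H}P^2\one_2} \lesssim (R_1R_2/\tau)^{3/2}.
\]

Let $X$ be one of the operators in Lemma \ref{Gauge}(iii); it commutes with
$P$. Take $\phi \in C_c^\infty(\abs x < 1)$ equal to one near the origin,
and put
\[
  X^\flat = (2\pi)^{-4}\int\widehat\phi(\xi)\,
  e^{i\tau^{-1/8}\xi\cdot x}Xe^{-i\tau^{-1/8}\xi\cdot x}\,d\xi .
\]
The kernel of $X^\flat$ is that of $X$ multiplied by
$\phi(\tau^{-1/8}(x - y))$. So $X^\flat$ enlarges supports by at most
$\tau^{1/8}$. All moments of $\widehat\phi$ of positive order vanish, and
Taylor's formula gives
\[
  \norm{X - X^\flat} \lesssim \tau^{-3}\max_{\abs\gamma = 24}
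  \norm{\operatorname{ad}^\gamma X} \lesssim \tau^{-3/2}.
\]
It follows that
\begin{equation}\label{Dispersive}
  \norm{\one_1O(t)e^{-i(t-t')H}P^2O(t')^*\one_2} \lesssim
  \Bigl(\frac{(R_1 + \tau^{1/8})(R_2 + \tau^{1/8})}{\tau}\Bigr)^{3/2}.
\end{equation}
The left hand side is also $O(1)$ for all $t,t'$.

Choose measurable centres $y_R(t)$, and define $\mathcal S_R : L^2 \to
L^2L^2$ by
\[
  \mathcal S_Ru_0 = R^{-1}\one_{\abs{x - y_R(t)} < R}\,O(t)e^{-itH}Pu_0 .
\]
By Schur's test, \eqref{Homogeneous} follows if we show, uniformly in the
centres, that
\begin{equation}\label{OffDiagonal}
  \norm{\mathcal S_{R_1}\mathcal S_{R_2}^*} \lesssim (R_1/R_2)^{1/32},
  \qquad 1 \le R_1 \le R_2 .
\end{equation}
Put $T = R_1^{1/4}R_2^{7/4}$. Consider the contribution to
$\mathcal S_{R_1}\mathcal S_{R_2}^*$ of any set of pairs $(t,t')$ with
$\tau \ge T$. By \eqref{Dispersive} and Young's inequality, its norm is
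\begin{align*}
  &\lesssim \frac{1}{R_1R_2}\Bigl((R_1R_2)^{3/2}T^{-1/2}
    + R_2^{3/2}T^{-5/16} + T^{-1/8}\Bigr) \\
  &\lesssim (R_1/R_2)^{3/8} + R_2^{-3/64} \lesssim (R_1/R_2)^{1/32}.
\end{align*}
If $R_1 = R_2 = R$, the pairs with $\tau < T = R^2$ contribute $O(1)$, by
the trivial bound. Hence $\norm{\mathcal S_R} \lesssim 1$.

In general, divide the time axis into intervals $I_n$ of length $T$. Pairs
of intervals which are neither equal nor adjacent have just been dealt
with. The others contribute at most a constant times
\[
  \norm{\mathcal S_{R_1}}\sup_n\norm{\one_{I_n}\mathcal S_{R_2}}
  \lesssim T^{1/2}/R_2 = (R_1/R_2)^{1/8},
\]
where the second factor was bounded using only unitarity. This proves
\eqref{OffDiagonal} and \eqref{Homogeneous}.

To prove Theorem \ref{EndpointTheorem}, take $O$ to be the identity. By
scaling and \eqref{SmallR},
\[
  \sum_R\norm{m_R(u_\la)}_{L^2_t}^2 \lesssim \la\norm{P_\la u_0}_{L^2}^2 .
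\]
Majorize the indicator of a ball of radius $R$ by a rescaled Schwartz
function with Fourier support in $\abs\xi \le 1/R$. The products of this
function with the pieces $u_\la$, $\la > 8/R$, are almost orthogonal. Using
\eqref{SmallR} for the other pieces, we get
\[
  m_R(u)^2 \lesssim \sum_{\la > 8/R}m_R(u_\la)^2
  + \Bigl(\sum_{\la \le 8/R}\la R\,m_{1/\la}(u_\la)\Bigr)^2 .
\]
Summing over $R$ and integrating in time gives the first assertion. The
second follows because the kernel of $\Delta^{-1}$ is a multiple of
$\abs x^{-2}$, so that
$\abs{\Delta^{-1}(uv)} \lesssim \sum_Rm_R(u)m_R(v)$.

\end{document}
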